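\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem*{klem}{Key-Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Otop}{\mathcal O^{\mathrm{top}}}
\newcommand{\Sh}{\mathit{Sh}}
\newcommand{\bSh}{\overline{\mathit{Sh}}}
\newcommand{\bX}{\overline{X}}
\newcommand{\un}{\mathrm{un}}
\newcommand{\et}{\mathrm{et}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\ord}{\mathrm{ord}}
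\newcommand{\taf}{\mathit{taf}}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\eo}{\mathit{eo}}
\newcommand{\Eo}{\mathit{Eo}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title{On Compactified Topological Automorphic Forms\\ and the Spectra $\eo_4$ and $\eo_6$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We extend the Behrens--Lawson sheaf of $E_\infty$-ring spectra over the toroidal boundary of the Shimura stacks for $U(n-1,1)$, for every $n$, and we remove the $p$--completion from its definition. Applied to the curves $y^m=x^{m+1}+\cdots$, this yields connective $E_\infty$-rings with polynomial homotopy and explicit genera in heights three, four and six. At the primes $5$ and $7$ it yields the conjectured connective higher real $K$-theories $\eo_4$ and $\eo_6$.
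\end{abstract}

\section{Introduction}

Elliptic cohomology began with a genus and Landweber's criterion \cite{LRS}. The passage from there to the connective spectrum $\tmf$ takes three steps \cite{DFHH}. One lifts the structure sheaf of the $p$--completed moduli stack of elliptic curves to a sheaf of $E_\infty$-rings, one extends this sheaf over the cusp, and one glues the primes to the rational theory. Then $\tmf$ is the connective cover of the global sections. Hill and Lawson \cite{HL16} carried out these steps for modular curves with level structure.

\bigskip

In height $n$, Behrens and Lawson \cite{BL10} took the first step. Using a theorem of Lurie, they constructed a sheaf of $E_\infty$-rings on the $p$--completion of a Shimura stack for $U(n-1,1)$, where $p$ is a split prime. There is further work on Shimura curves \cite{HL10,BL11,Law15}, hence in height two. To our knowledge, neither of the two remaining steps has been taken for $n\geq3$. Lurie's theorem does not apply at the boundary, where the abelian scheme degenerates, and the formal group is only visible after $p$--completion.

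Von Bodecker and Thyssen approach the uncompleted theory by way of curves. In \cite{BT16} they attach a genus to a family of curves of genus two, prove that it is $p$--integral, and obtain $p$--local homology theories of height two. In \cite{BT17} they use Picard curves to reach height three at the primes $7$ and $13$. These theories are periodic, and no $E_\infty$-structure is constructed on them.

Curves also underlie an older proposal for higher analogues of $\tmf$. Gorbounov and Mahowald \cite{GM} related the family $y^{p-1}=x^p+a_1x^{p-1}+\dots+a_p$ to the higher real $K$-theory $EO_{p-1}$. It has been expected since then that this family belongs to a connective ring spectrum $\eo_{p-1}$, as it does to $\tmf$ for $p=3$. Hill \cite{Hill} computed the homotopy of $\eo_4$ on the assumption that this spectrum exists, and Behrens and Hopkins \cite{BH} compared $EO_{p-1}$ with topological automorphic forms.

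\bigskip

In this paper we take the two missing steps at all heights, and then construct these connective spectra.

\begin{thm}\label{thmA}
Let $K$ be an imaginary quadratic field, and let $\Sh$ be the Shimura stack of a hermitian $\cO_K$--lattice of signature $(n-1,1)$, $n\geq2$, with any level structure. Invert the non-split primes and the primes dividing the level or the discriminant of the lattice. Then the toroidal compactification $\bSh$ carries an \'etale sheaf $\Otop$ of Landweber exact $E_\infty$-rings with
\[
\pi_{2k}\Otop=\omega^{k},\qquad \pi_{2k+1}\Otop=0,
\]
where $\omega$ is the line bundle of automorphic forms of weight one. At each remaining prime $p$, the $p$--completion of $\Otop$ realizes the one-dimensional summand of the formal group of the universal semi-abelian scheme. Its restriction to $\Sh$ is the sheaf of Behrens and Lawson.
\end{thm}

The proof uses no obstruction theory. The boundary lies in the ordinary locus, and we show that the ordinary locus, boundary included, is the quotient of a perfect object by a group of multiplicative type. Perfect rings lift uniquely to the sphere spectrum, and so does the group action. Taking invariants gives a lift of the ordinary locus, which agrees with Lurie's away from the boundary. The completion is then removed with the help of an Adams operation.

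\bigskip

We apply the construction to the curves
\begin{equation}\label{family}
C_f\colon\ y^m=f(x)=x^{m+1}+a_1x^m+\dots+a_{m+1},\qquad m\in\{3,4,6\}.
\end{equation}
Give $a_i$ the degree $2mi$, and define a rational genus $\varphi_m$ by
\begin{equation}\label{genus}
\sum_{k\geq0}\varphi_m[\CC P^k]\,t^k=\big(1+a_1t^m+\dots+a_{m+1}t^{m(m+1)}\big)^{-1/m}.
\end{equation}
For $m=3$ these are the Picard curves. The genus of \cite{BT16} is the specialization of $\varphi_4$ to $f=x(x^2-2\alpha x+\beta)^2$.

\begin{thm}\label{thmB}
Let $m\in\{3,4,6\}$, and let $p\equiv1\bmod m$ be a prime with $p>m+1$. There is a connective $E_\infty$-ring $\taf_m$ with
\[
\pi_*\taf_m=\ZZ_{(p)}[a_2,\dots,a_{m+1}],
\]
and a complex orientation of it which induces $\varphi_m$, with $a_1=0$. The ring $\pi_*\taf_m$ is finite and free over $\ZZ_{(p)}[v_1,\dots,v_m]$.
\end{thm}

The excluded primes $p=m+1$ are those of Gorbounov and Mahowald. Put $\cR=\ZZ_{(p)}[a_1,\dots,a_{m+1}]$, and let $(\cR,\cR[r])$ be the graded Hopf algebroid of the translations $x\mapsto x+r$.

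\begin{thm}\label{thmC}
Let $p=5$ or $p=7$. There is a connective $E_\infty$-ring $\eo_{p-1}$ which realizes $(\cR,\cR[r])$: the comodule algebra $BP_*\eo_{p-1}$ is the one induced from this Hopf algebroid by the genus $\varphi_{p-1}$. In particular, the Adams--Novikov spectral sequence has the form
\[
\Ext_{\cR[r]}(\cR,\cR)\ \Longrightarrow\ \pi_*\eo_{p-1}.
\]
If $Y$ is the $2(p-1)^2$--skeleton of $BP$, then
\[
\pi_*(\eo_{p-1}\wedge Y)\cong\ZZ_{(p)}[a_1,\dots,a_{p-1}].
\]
\end{thm}

\subsubsection*{Remarks}

We make no claim at non-split primes, nor about $\eo_{p-1}$ for $p\geq11$. The restriction on $m$ is the half-integrality condition of Deligne and Mostow \cite{DM,Mos}.

The description of the ordinary locus by splittings of the connected--\'etale sequence goes back to Serre--Tate theory \cite{Katz}; the resulting perfect Igusa varieties are studied in \cite{CS}. Our integrality argument for $\varphi_m$ is that of \cite{BT16}. The deduction of Theorem \ref{thmC} from a gap in homotopy groups is modelled on Mathew's treatment of $\tmf$ \cite{Mat}.

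\section{Preliminaries}

We recall what we need about toroidal compactifications and about Lurie's construction.

\subsection{Degenerating abelian schemes}

Let $\Sh$ and its base ring be as in Theorem \ref{thmA}. The following is contained in \cite[Theorems 6.4.1.1 and 7.2.4.1]{Lan}; the boundary in signature $(n-1,1)$ is also described in \cite[\S2]{How}.

\begin{itemize}
\item[(S1)] $\Sh$ is the complement of a smooth relative divisor $D$ in a smooth proper Deligne--Mumford stack $\bSh$. The universal abelian scheme extends to a semi-abelian scheme $A$ with $\cO_K$--action, whose fibres over $D$ have a non-trivial toric part. The action splits the bundle of invariant differentials as $\omega\oplus\omega'$, with ranks $1$ and $n-1$. The Kodaira--Spencer map is an isomorphism
\begin{equation}\label{KS}
\omega\otimes\omega'\cong\Omega^1(\log D).
\end{equation}
\item[(S2)] At principal level $\ell\geq3$ there are no automorphisms. After an \'etale base change, $D$ is a disjoint union of abelian schemes with ample conormal bundle. The bundle $\omega\otimes\det\omega'$ has degree zero on curves in $D$, and positive degree on every other complete curve in a fibre of $\bSh$.
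\end{itemize}

The last sentence also holds for $\omega$ itself. Indeed, over $\CC$ the bundle $\omega^{-1}\otimes\det\omega'$ is the flat bundle of a determinant character, which has finite order. It is therefore numerically trivial on every fibre.

\bigskip

Now fix a split prime $p$ and an embedding $\cO_K\subset\ZZ_p$, with prime ideal $\mathfrak p$. By a \emph{versal family} we mean a triple $(\bX,D,A)$ over $\ZZ_p$ with the properties in (S1), where $A$ is abelian over $X=\bX\setminus D$ and carries there a compatible polarization of degree prime to $p$. We do not ask that $\bX$ be a Shimura stack.

Over $X$, the $p$--divisible group $\GG=A[\mathfrak p^\infty]$ has dimension one and height $n$. By \eqref{KS} it is a universal deformation at each closed point of the special fibre. Over the $p$--completion of $\bX$, the formal group of $A$ has a summand $\widehat\GG$ with cotangent line $\omega$.

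Let $\bX^{\ord}$ be the complement of the closed subset of the special fibre on which $\widehat\GG$ has height greater than one. At a point of $D$, the toric part accounts for all of $\omega$. Hence $D\subset\bX^{\ord}$, and $\bX=X\cup\bX^{\ord}$ is an open cover.

\subsection{Lurie's construction}\label{lurie}

We define sheaves by their values on affine \'etale $U=\Spec B$. We write $B_0=B/p$, and $\widehat B$ for the $p$--completion. A functor from such $U$ to $E_\infty$-rings is an \emph{even lift of $\omega$} if its homotopy ring is naturally identified with $\bigoplus_{k\in\ZZ}\omega^k(U)$, with $\omega^k$ in degree $2k$. A \emph{$p$--complete even lift} is defined likewise, with $\omega^k(U)$ replaced by its completion. Since quasi-coherent sheaves are acyclic on affines, such functors are \'etale sheaves.

In the following statements from \cite{Lur}, $Q$ is a connective $p$--complete $E_\infty$-ring.

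\begin{itemize}
\item[(L1)] A perfect $\FF_p$--algebra $\kappa$ has a ring of spherical Witt vectors $\Sph W(\kappa)$. It is $p$--complete, it has $\pi_*\Sph W(\kappa)=W(\kappa)\otimes\pi_*\Sph$, and $\Map(\Sph W(\kappa),Q)$ is the \emph{set} $\Hom(\kappa,\pi_0Q/p)$ \cite[\S5.2]{Lur}.
\item[(L2)] \'Etale $p$--divisible groups, those of multiplicative type, and connected--\'etale sequences all lift uniquely from $\pi_0Q/I$ to $Q$, for any ideal of definition $I$ \cite[\S\S2.5, 3.1]{Lur}.
\item[(L3)] For $U$ \'etale over $X$ there is a universal spectral deformation ring $B^{\un}$, with $\pi_0B^{\un}=\widehat B$. The space $\Map(B^{\un},Q)$ is the colimit, over the ideals of definition $I$, of the spaces of triples consisting of a $p$--divisible group over $Q$, a map $B_0\to\pi_0Q/I$, and an isomorphism of the two resulting groups over $\pi_0Q/I$ \cite[\S\S3.1, 3.4]{Lur}.
\item[(L4)] A one-dimensional formal group over an $E_\infty$-ring has an orientation classifier, which is functorial and compatible with base change. For the multiplicative formal group over $\Sph$ it is $KU$. For the identity component of the universal deformation over $B^{\un}$ it is a $p$--complete even lift of $\omega$ with formal group $\widehat\GG$ \cite[\S\S4.3, 6.4, 6.5]{Lur}.
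\end{itemize}

The lift in (L4) is the sheaf of Lurie's theorem, and thus the sheaf of \cite{BL10}; see \cite{Dav} for this deduction.

\section{TAF on the compactified Shimura stack}

We find multiplicative coordinates along the boundary, use them to lift the ordinary locus to the sphere spectrum, and finally remove the completion. Until Section \ref{decomplete}, $(\bX,D,A)$ is a versal family over $\ZZ_p$.

\subsection{Coordinates on the ordinary locus}

Let $U=\Spec B$ be \'etale over $\bX^{\ord}$. Over $\widehat B$, the formal group of $A$ is a formal torus. Its torsion gives subgroups of multiplicative type in $A[\mathfrak p^\infty]$ and $A[\bar{\mathfrak p}^\infty]$, of heights $1$ and $n-1$. Write the first as $T^\circ\otimes\mu_{p^\infty}$, and let $T^{\et}$ be the character group of the second. Thus $T^\circ$ and $T^{\et}$ are $\ZZ_p$--local systems on all of $\Spec\widehat B$. On the complement of $D$ in $\Spec\widehat B$, the Weil pairing gives an exact sequence
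\begin{equation}\label{ce}
0\to T^\circ\otimes\mu_{p^\infty}\to\GG\to T^{\et}\otimes\QQ_p/\ZZ_p\to0 .
\end{equation}
Put
\[
L=T^{\et}\otimes(T^\circ)^{-1},\qquad H_r=\Hom(L,\mu_{p^r}).
\]
The splittings of the $p^r$--torsion of \eqref{ce} form an $H_r$--torsor over the complement of $D$. Let $B_r$ be the normalization of $\widehat B$ in this torsor.

\begin{prop}\label{kummer}
The algebra $B_r$ is finite flat over $\widehat B$, and it restricts to the torsor away from $D$. The action of $H_r$ extends to $B_r$, with invariants $\widehat B$. Moreover, $B_r/p\cong B_0^{1/p^r}$ as $B_0$--algebras.
\end{prop}

\begin{proof}
The ring $\widehat B$ is excellent, so we may check the claims over its completed strict local rings $S$ at closed points. Let $t$ be an equation of $D$ in $S$, or put $t=1$ if the point is not on $D$. Over $S$ the local system $L$ is constant, and $S[1/t]$ has trivial Picard group. By Kummer theory the torsor is given by a homomorphism
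\[
q\colon L\to S[1/t]^\times/p^r .
\]

The character groups of the two formal tori trivialize their cotangent bundles, so that $L\otimes\cO=\omega\otimes\omega'$. By Katz's theorem \cite[\S3.7]{Katz}, the map $d\log q$ agrees up to sign with the Kodaira--Spencer map on the special fibre away from $D$. By \eqref{KS}, it therefore induces an isomorphism from $L\otimes S/p$ to $\Omega^1(\log D)\otimes S/p$.

Suppose that the point lies on $D$. Taking residues, we see that the order of vanishing along $D$ is a surjection $L\to\ZZ/p^r$. So we can choose a basis of $L$ whose image is represented by an equation $q_1$ of $D$ and by units $q_2,\dots,q_{n-1}$. We may take these units to be $1$ modulo the maximal ideal, since the residue field is perfect. The forms $d\log q_i$ are a basis of the logarithmic differentials, hence
\[
S=W(\bar\FF_p)[\![q_1,\,q_2-1,\dots,\,q_{n-1}-1]\!].
\]
Off $D$ the same holds with $q_1-1$ in place of $q_1$.

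The ring $S[q_1^{1/p^r},\dots,q_{n-1}^{1/p^r}]$ is again a power series ring over $W(\bar\FF_p)$. It is therefore normal, and equal to $B_r\otimes S$. The group $H_r=\mu_{p^r}^{\,n-1}$ acts on it by scaling the roots, and its reduction is $(S/p)^{1/p^r}$. All claims follow.
\end{proof}

Thus $B_\infty=\colim B_r$ is $p$--torsion free, its reduction modulo $p$ is the perfection $B_0^{\pf}$, and its completion is $W(B_0^{\pf})$. It is acted on by $H=\lim H_r$, whose character group is $M=L\otimes\QQ_p/\ZZ_p$. Along $D$ the action is not free, but this will not matter.

\subsection{Lifting to the sphere spectrum}

\begin{klem}
There is a functor $U\mapsto\cO^{\un}(U)$, from affine schemes \'etale over $\bX^{\ord}$ to connective $p$--complete $E_\infty$-rings, with
\[
\pi_*\cO^{\un}(U)=\widehat B\otimes\pi_*\Sph .
\]
For $U$ disjoint from $D$ there is a natural equivalence $B^{\un}\simeq\cO^{\un}(U)$, which is the identity on $\pi_0$.
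\end{klem}

\begin{proof}
Let $Q$ be a connective $p$--complete $E_\infty$-ring. A homomorphism $y\colon B_0\to\pi_0Q/p$ determines a local system $y^*M$ on the \'etale site of $\operatorname{Spf}Q$. Let $H_y(Q)$ be the grouplike $E_\infty$-space of homomorphisms from $y^*M$ to the strict multiplicative group. If $y^*M$ is constant, this is $\Map(\Sph[M],Q)$.

Let $\Phi_y$ be the set of extensions of $y$ to $B_0^{\pf}$. By Proposition \ref{kummer}, the discrete group $H_y(\pi_0Q/p)$ acts on $\Phi_y$. We let $H_y(Q)$ act through this group and form the bar construction
\[
N_k(Q)=\coprod_y\ \Phi_y\times H_y(Q)^k .
\]
This is a simplicial space, natural in $Q$ and in $U$. No choices are involved, because $\Phi_y$ is a set.

By (L1), the functor $N_0$ is corepresented by $W^0=\Sph W(B_0^{\pf})$. Consequently $N_k$ is corepresented by the $p$--completed group algebra $W^k$ of $M^k$ over $W^0$. This algebra is the completed colimit of the group algebras of the $M[p^r]^k$, which are defined by finite \'etale descent. By the Yoneda lemma the $W^k$ form a cosimplicial $E_\infty$-ring, and we define
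\[
\cO^{\un}(U)=\Tot W^\bullet .
\]

Each $W^k$ has homotopy $\pi_0W^k\otimes\pi_*\Sph$. The cosimplicial ring $\pi_0W^\bullet$ is the completed Hochschild complex for the action of $H$ on $B_\infty$. Indeed, the two coactions on $W(B_0^{\pf})$ agree modulo $p$, and a map from this ring to a $p$--complete ring is determined by its reduction. The groups $H_r$ are of multiplicative type, so taking invariants is exact. Hence $\pi_0W^\bullet$ is a resolution of $\widehat B$, and it remains a resolution modulo each power of $p$. The Bousfield--Kan spectral sequence is therefore concentrated on the zero line, and gives the stated homotopy groups.

\medskip

Now let $U$ be disjoint from $D$. By (L2), the sequence \eqref{ce} lifts to the universal deformation over $B^{\un}$. Its splittings form an $H$--torsor. Once $T^{\et}$ is trivialized, a splitting is a tuple of $n-1$ points of the Tate module of the deformation, with prescribed images in $T^{\et}$. So the torsor is represented by a faithfully flat $B^{\un}$--algebra. Let $V$ be the $p$--completion of this algebra.

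By (L3), a map $V\to Q$ is a deformation over $Q$ together with a splitting. A split deformation is the sum of an \'etale group and a group of multiplicative type. By (L2) it is determined, up to contractible choice, by its reduction modulo an ideal of definition $I$. What remains is a map $B_0\to\pi_0Q/I$ and a splitting of the pullback of \eqref{ce}. By Proposition \ref{kummer} this is the same as a map $B_0^{\pf}\to\pi_0Q/I$. Since $B_0^{\pf}$ is perfect, such maps lift uniquely through nilpotent ideals in characteristic $p$. We obtain
\[
\Map(V,Q)=\colim_I\Hom(B_0^{\pf},\pi_0Q/I)=\Hom(B_0^{\pf},\pi_0Q/p)=N_0(Q).
\]
This set is unchanged when $Q$ is replaced by $\pi_0Q/p$. By naturality, the action of $H_y(Q)$ on splittings is therefore the action used above. Thus the completed \v Cech nerve of $B^{\un}\to V$ is $W^\bullet$, and faithfully flat descent gives $B^{\un}\simeq\Tot W^\bullet$. On $\pi_0$, both sides are identified with the subring $\widehat B$ of the completion of $B_\infty$.
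\end{proof}

\begin{prop}\label{complete}
A versal family carries a $p$--complete even lift $\cO_p$ of $\omega$ with formal group $\widehat\GG$, which restricts on $X$ to the sheaf of Lurie's theorem. For each integer $\lambda$ prime to $p$, it has an automorphism $\psi^\lambda$ which acts on $\pi_{2k}$ by $\lambda^k$.
\end{prop}

\begin{proof}
For $U$ over $\bX^{\ord}$, the group $T^\circ\otimes\mu_{p^\infty}$ lifts uniquely to $\cO^{\un}(U)$. Let $\cO_p(U)$ be the orientation classifier of its formal group.

The completed tower of finite \'etale covers that trivializes $T^\circ$ is a faithfully flat extension $\widetilde B$ of $\cO^{\un}(U)$, and it is flat over $\Sph$. By (L4), the base change of $\cO_p(U)$ to $\widetilde B$ is $\widetilde B\wedge KU$, whose homotopy is the Laurent ring over $\pi_0\widetilde B$ on the Bott class. By descent, $\cO_p(U)$ is even with $\pi_{2k}=\omega^k(U)^\wedge_p$, and its formal group is $\widehat\GG$.

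On $X\cap\bX^{\ord}$, the Key-Lemma and (L2) identify both the base rings and the formal groups with those of Lurie's construction. So the two sheaves of orientation classifiers agree there, and they glue. Multiplication by $\lambda$ on the formal group is compatible with these identifications. It induces an automorphism of the orientation classifier, which, or whose inverse, acts on $\pi_2=\omega$ by $\lambda$.
\end{proof}

\subsection{Removing the completion}\label{decomplete}

Put $\lambda_p=2$ for odd $p$, and $\lambda_2=3$.

\begin{prop}\label{glue}
Let $Z$ be a Deligne--Mumford stack, flat over $\ZZ$, with a line bundle $\omega$. Suppose that for each prime $p$ we are given a $p$--complete even lift $\cO_p$ of $\omega$, with an automorphism acting on $\pi_{2k}$ by $\lambda_p^k$. Then there is an even lift $\Otop$ of $\omega$ whose $p$--completions are the $\cO_p$.
\end{prop}

Here $\cO_p=0$ if $p$ is invertible on $Z$.

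\begin{proof}
Consider the presheaf $\cA(U)=\QQ\otimes\prod_p\cO_p(U)$, with the product automorphism $\psi$. It acts on $\pi_{2k}\cA$ by $\lambda^k$, where $\lambda=(\lambda_p)\in\widehat\ZZ^\times$. For $j\neq k$, the element $\lambda^j-\lambda^k$ is non-zero at every prime and a unit at almost all primes. So it is invertible in $\QQ\otimes\widehat\ZZ$.

It follows that the homotopy fixed points of $\psi$ have homotopy only in degrees $0$ and $-1$. Their connective cover is the discrete ring $\cA_0=\pi_0\cA$. In this way $\cA$ becomes an $E_\infty$-algebra over $\cA_0$, and $\psi$ becomes $\cA_0$--linear. Likewise, the fibre of $\psi-\lambda$ has homotopy only in degrees $2$ and $1$. Its $2$--connective cover provides a map of $\cA_0$--modules $\Sigma^2\pi_2\cA\to\cA$ which is the identity on $\pi_2$.

Restricting along $B_\QQ\to\cA_0(U)$ and $\omega(U)_\QQ\to\pi_2\cA(U)$, we obtain an $E_\infty$-map from $\Sym_{B_\QQ}(\Sigma^2\omega(U)_\QQ)$ to $\cA(U)$. It sends local generators of $\omega$ to units. It therefore extends over the localization $\cO_\QQ(U)$ at these generators, which has $\pi_{2k}=\omega^k(U)_\QQ$ and no odd homotopy. Every step is functorial in $U$, and we put
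\[
\Otop=\cO_\QQ\times_{\cA}\prod_p\cO_p .
\]
Since $B$ is torsion free, the sequence
\[
0\to B\to B_\QQ\oplus\prod_pB^\wedge_p\to\QQ\otimes\prod_pB^\wedge_p\to0
\]
is exact. Tensored with $\omega^k$, it is the Mayer--Vietoris sequence of the pullback. Hence $\Otop$ is an even lift of $\omega$. The other two corners of the square are rational, which gives the claim about completions.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
For a prime $p$ that has not been inverted, $\bSh\otimes\ZZ_p$ is the disjoint union of two versal families, one for each prime of $K$ above $p$. Apply Propositions \ref{complete} and \ref{glue}. Landweber's criterion may be checked after completion at each prime. On $\Sh$ it holds because $\GG$ is a universal deformation at every closed point. Near $D$ it holds because $p$ is not a zero divisor and $v_1$ is invertible modulo $p$.
\end{proof}

\section{The geometry of a family of superelliptic curves}

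From now on $m\in\{3,4,6\}$, $K=\QQ(\zeta_m)$, and $p\equiv1\bmod m$. We compare the moduli stack of the curves \eqref{family} with a versal family. Over $\CC$ this comparison is due to Deligne and Mostow; we need it integrally, including the case $p=m+1$.

\subsection{The moduli stack and its formal group}

Let $\cM$ be the quotient of $\Spec\cR$ by the substitutions
\[
(x,y)\mapsto(\lambda^{-m}x+r,\ \lambda^{-m-1}y).
\]
It is the stack of the graded Hopf algebroid $(\cR,\cR[r])$. Its tautological line bundle $\omega$ is generated by $dx/y$. Let $P\subset\cM$ be the open substack where $f$ has at least two distinct roots, and let $P^\circ\subset P$ be the open substack where the discriminant $\delta$ is invertible.

Choosing a root of $f$ and moving it to $0$ defines a finite flat cover of $P$ by the weighted projective stack
\[
P_1=\PP(m,2m,\dots,m^2),
\]
with coordinates $a_1,\dots,a_m$. So $P$ is proper over $\ZZ_{(p)}$ and $\omega$ is ample on it. It is smooth of relative dimension $m-1$. It is a Deligne--Mumford stack, because an infinitesimal automorphism amounts to an equation $(r+sx)f'=(m+1)sf$, which forces $f$ to have a single root. If $p>m+1$, we can normalize $a_1=0$, and then $P=\PP(2m,3m,\dots,(m+1)m)$.

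\bigskip

For $\delta\neq0$, the holomorphic differentials on $C_f$ have the basis $x^idx/y^j$ with $0\leq i<j<m$. Let $A_f$ be the Prym variety, that is, the part of the Jacobian on which $\mu_m$ acts through primitive characters. It has an action of $\cO_K$ and a polarization of degree dividing a power of $m$. Its differentials are
\begin{equation}\label{diffs}
\omega=\langle dx/y\rangle,\qquad\omega'=\langle x^idx/y^{m-1}:0\leq i\leq m-2\rangle .
\end{equation}

We will repeatedly use the following observation. Let $B$ be a torsion free $\ZZ_{(p)}$--algebra in which $\delta$ is not a zero divisor modulo $p$. Then:
\begin{equation}\label{principle}
\text{an element of $B[1/p]$ which lies in $B[1/\delta]^\wedge_p$ lies in $B$.}
\end{equation}
Two formal groups over $B$ with the same cotangent line are canonically isomorphic over $B[1/p]$, through their logarithms. By \eqref{principle}, this isomorphism is integral as soon as it is integral over $B[1/\delta]^\wedge_p$.

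\begin{prop}\label{formal}
The formal group law $F_m$ of $\varphi_m$ is defined over $\cR$ and descends to a formal group over $\cM$. Over the $p$--completion of $P^\circ$ it is the summand $\widehat\GG$ of the formal group of $A_f$.
\end{prop}

\begin{proof}
At the point at infinity, $C_f$ has a parameter $t$ with $x=t^{-m}$ and
\[
y=t^{-m-1}\big(1+a_1t^m+\dots+a_{m+1}t^{m(m+1)}\big)^{1/m}.
\]
So $-dx/my$ is $dt$ times the series \eqref{genus}. Over $\cR[1/\delta]^\wedge_p$, follow the Abel--Jacobi map by the projection to $\widehat\GG$. This map pulls a generator of the invariant differentials back to $-dx/my$. Hence it is an isomorphism of formal lines, and the group law of $\widehat\GG$ in the coordinate $t$ is $F_m$. By \eqref{principle}, the coefficients of $F_m$ lie in $\cR$. The substitutions act on $t$ by integral power series and multiply $dx/y$ by $\lambda$, so they are isomorphisms of the group laws.
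\end{proof}

\subsection{The period map}

We now work over $\ZZ_p$. The Prym variety defines a map $\tau\colon P^\circ\to\Sh$ to the Shimura stack of the lattice $H_1(A_f,\ZZ)$. This lattice has signature $(m-1,1)$ and is self-dual away from $m$.

\begin{prop}\label{etale}
The map $\tau$ is representable and \'etale.
\end{prop}

\begin{proof}
A substitution that acts trivially on the differentials \eqref{diffs} has $\lambda=1$ and $r=0$, so $\tau$ is representable. The cotangent space of $P^\circ$ consists of the quadratic differentials on $\PP^1$ with at most simple poles at $\infty$ and at the roots of $f$. It has the basis $x^idx^2/f$ with $0\leq i\leq m-2$. The codifferential of $\tau$ is the multiplication map from $\omega\otimes\omega'$ to this space, and by \eqref{diffs} it is an isomorphism.
\end{proof}

\begin{prop}\label{norm}
Let $V$ be a discrete valuation ring over $\ZZ_p$. Suppose that $f\in V[x]$ has $\delta\neq0$, that its reduction has at least two distinct roots, and that $A_f$ has a semi-abelian model over $V$. Then $dx/y$ generates the line bundle $\omega$ of this model.
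\end{prop}

\begin{proof}
We may extend $V$. So we can assume that the roots $x_j$ lie in $V$. Since the cover $C_f\to\PP^1$ is tame, we can also assume the following: the normalization $\mathcal C$ in $C_f$ of the stable model of $(\PP^1;x_j,\infty)$ is semistable, and it is \'etale over that model at the generic points of the special fibre.

The components of the stable model correspond to discs $|x-x_i|\leq|\rho|$ with $|\rho|\leq1$, and the unit disc is among them. At the generic point of such a component we have $dx/y=\rho\,du/y$, where $u=(x-x_i)/\rho$, and
\[
|y|^m=\prod_j\max\big(|\rho|,|x_i-x_j|\big)\geq|\rho|^m,
\]
because one of the $m+1$ factors equals $1$. For the unit disc there is equality. Hence $dx/y$ is a section of the dualizing sheaf of $\mathcal C$, and it is not divisible by a uniformizer.

The sections of the dualizing sheaf are the invariant differentials of the semi-abelian model of the Jacobian. The claim follows, since $A_f$ is a factor of the Jacobian up to an isogeny of degree invertible in $V$.
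\end{proof}

Choose a prime $\ell\equiv1\bmod m$ which is a primitive root modulo $p$. Let $\Sh_\ell\to\Sh$ be the cover of principal level $\ell$, with group $\Gamma\cong GL_m(\FF_\ell)\times\FF_\ell^\times$, and let $P^\circ_\ell$ be its pullback along $\tau$. Let $\bX_\ell$ be the normalization of $\bSh_\ell$ in $P_\ell^\circ$, and put
\[
\bX=[\bX_\ell/\Gamma].
\]
By Proposition \ref{etale} and Zariski's main theorem, $P^\circ$ is a dense open substack of $\bX$. We pull $A$ back to $\bX$, write $D$ for the reduced preimage of the boundary, and put $X=\bX\setminus D$.

\begin{prop}\label{compare}
The triple $(\bX,D,A)$ is a versal family. The inclusion of $P^\circ$ in $P$ extends to a proper map $\pi\colon\bX\to P$ with
\[
\pi^*\omega=\omega,\qquad\pi^*F_m=\widehat\GG,\qquad R\pi_*\cO_{\bX}=\cO_P .
\]
\end{prop}

\begin{proof}
\emph{The map $\pi$.} Every point of $\bX_\ell$ is the centre of a discrete valuation whose generic point lies in $P^\circ_\ell$. As $P$ is proper, Proposition \ref{norm} shows that $P$ and $\bX_\ell$ induce the same integral structure on $\omega$ at any such valuation. Since $\bX_\ell$ is normal, the elements of the graded ring $\mathcal I=\bigoplus_{k\geq0}H^0(P,\omega^k)$ extend to sections over $\bX$. Those of positive degree have no common zero there.

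Let $\widetilde X$ and $\widetilde P$ be the $\GG_m$--torsors of trivializations of $\omega$ over $\bX$ and $P$. We have obtained an equivariant map from $\widetilde X$ to $\Spec\mathcal I\setminus V(\mathcal I_+)$, which is the coarse space of $\widetilde P$. A point of $\widetilde P$ has automorphisms only if $f$ is invariant under a non-trivial translation. Then $p=m+1$ and $f=x^p-r^{p-1}x+a_p$ in characteristic $p$, so that $\delta\neq0$. Thus $\widetilde P$ agrees with its coarse space near $\delta=0$.

The part of $\widetilde X$ where $\delta\neq0$ is just the torsor over $P^\circ$. Indeed, this torsor is open and dense in it, and is proper over the locus $\delta\neq0$ of the coarse space. So the map lifts to $\widetilde P$. It descends to a proper birational map $\pi$ with $\pi^*\omega=\omega$.

By (S2) and the ampleness of $\omega$ on $P$, the map $\pi$ is quasi-finite on $X$, and it contracts each component of a fibre of $D$ to a point. The fibres of $\pi$ are connected because $P$ is normal. Hence $\pi^{-1}\pi(D)=D$, and $\pi_*\cO=\cO$.

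\medskip

\emph{Versality.} Let $X_\ell$ be the preimage of $\Sh_\ell$ in $\bX_\ell$. We claim that the finite map $X_\ell\to\Sh_\ell$ is \'etale. By purity of the branch locus it suffices to check this in codimension one. By Proposition \ref{etale} and the quasi-finiteness of $\pi$, only the points over the generic point of the divisor $\delta=0$ remain. These have characteristic zero, so we may work over $\CC$.

Near a general point of this divisor two roots of $f$ collide. The integral of $dx/y$ between them is a unit times $\delta^{1/e}$, where
\[
\frac1e=\frac12-\frac1m,\qquad\text{so that}\quad e=6,\,4,\,3\quad\text{for}\quad m=3,\,4,\,6.
\]
The other periods are holomorphic. On $\delta=0$ they restrict to the period map of the configuration with the two roots merged, which is a local isomorphism \cite[\S\S3, 9]{DM}, \cite{Mos}. The local monodromy has order $e$, and has the same order modulo $\ell$. So $\delta^{1/e}$ is a coordinate on $X_\ell$ transverse to the divisor, and the period map is \'etale there. This proves the claim.

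By Abhyankar's lemma, $\bX_\ell$ is obtained \'etale locally from $\bSh_\ell$ by extracting a root, of order prime to $p$, of an equation of the boundary. So $\bX$ and $D$ are smooth over $\ZZ_p$, and \eqref{KS} continues to hold. The boundary of $\bX_\ell$ is finite \'etale over that of $\bSh_\ell$. It is thus again made up of abelian schemes with ample conormal bundle.

The generic points of the special fibre of $\bX$ lie in $P^\circ$. Hence $\pi^*F_m=\widehat\GG$, by Proposition \ref{formal} and \eqref{principle}.

\medskip

\emph{Higher direct images.} In characteristic zero $R^i\pi_*\cO$ vanishes for $i>0$, since $\pi$ is a proper birational map of smooth Deligne--Mumford stacks and quotient singularities are rational.

Let $z$ be a geometric point of $X$ in characteristic $p$, and let $g$ be an automorphism of $z$ which becomes trivial in $P$. Then $g$ acts trivially on $\widehat\GG=\pi^*F_m$. Automorphisms of $z$ act faithfully on $\GG$, so $g$ acts faithfully on its \'etale part. This part has height at most $m-1<p-1$, and so $g$ cannot have order $p$. Thus $\pi$ is quasi-finite and tame on $X$, and $R^i\pi_*\cO$ is supported on $\pi(D)$ for $i>0$.

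Finally, base change $\bX_\ell\to P$ to the strict henselization of $P$ at a closed point of $\pi(D)$. The boundary becomes a disjoint union of abelian schemes $D'$ over the strict henselization of $\ZZ_p$, which are permuted by $\Gamma$. The stabilizer of $D'$ preserves the toric part of $A[\ell]$, so it lies in a proper parabolic subgroup. The order of such a subgroup is a product of factors $\ell$ and $\ell^j-1$ with $j\leq m-1<p-1$. It is prime to $p$, by the choice of $\ell$.

Positive powers of the conormal bundle of $D'$ are ample, and have no higher cohomology. By the theorem on formal functions, the stalk of $R^i\pi_*\cO$ is therefore a direct summand of a sum of groups $H^i(D',\cO_{D'})$. These are $p$--torsion free. Since $R^i\pi_*\cO$ vanishes after inverting $p$, it is zero.
\end{proof}

\begin{cor}\label{sheafP}
The stack $P$ over $\ZZ_{(p)}$ carries an even lift $\Otop$ of $\omega$ with formal group $F_m$.
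\end{cor}

\begin{proof}
Let $\cO_p$ be the sheaf on $\bX$ from Proposition \ref{complete}. By Proposition \ref{compare} and the projection formula, its direct image under $\pi$ is a $p$--complete even lift of $\omega$ on $P$. It inherits the automorphism $\psi^2$, so Proposition \ref{glue} applies. The formal group of the resulting sheaf is $F_m$ over the completion of $P^\circ$, and hence everywhere by \eqref{principle}.
\end{proof}

\section{Connective TAF via superelliptic curves}

We now take connective covers of global sections, using the descent spectral sequence
\begin{equation}\label{dss}
E_2^{s,2k}=H^s(P,\omega^k)\ \Longrightarrow\ \pi_{2k-s}\Otop(P).
\end{equation}

\subsection{The primes $p>m+1$}

\begin{proof}[Proof of Theorem \ref{thmB}]
Here $P$ is a weighted projective stack, so \eqref{dss} has two rows. The row $s=0$ is $\ZZ_{(p)}[a_2,\dots,a_{m+1}]$, and the row $s=m-1$ lies in stems less than $-1$. Hence $\taf_m=\tau_{\geq0}\Otop(P)$ has the stated homotopy. Being even, it is complex orientable.

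By Corollary \ref{sheafP}, the group law of any orientation is strictly isomorphic to $F_m$ over $P$. The coefficients of the isomorphism are global sections of powers of $\omega$, so they lie in $\pi_*\taf_m$. We can therefore change the orientation so that it induces $\varphi_m$.

The map $\pi$ is surjective, so $F_m$ has height at most $m$ at every point of $P$ in characteristic $p$. Thus $v_1,\dots,v_m$ form a homogeneous system of parameters in $\FF_p[a_2,\dots,a_{m+1}]$. This ring is Cohen--Macaulay, so it is finite and free over $\FF_p[v_1,\dots,v_m]$. The last claim follows by Nakayama's lemma.
\end{proof}

\begin{rmk}
Proposition \ref{glue} treats all primes at once. So $\taf_m$ can be defined over the ring in which only the primes $p\not\equiv1\bmod m$ and $p\leq m+1$ are inverted.
\end{rmk}

\subsection{The primes $5$ and $7$}

Let $p=m+1$ with $m\in\{4,6\}$, and put
\[
\Eo=\Otop(P),\qquad\eo_{p-1}=\tau_{\geq0}\Eo .
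\]
The spectral sequence \eqref{dss} now has infinitely many rows.

From \eqref{genus} we read off $v_1=-a_1/m$, and a translation changes $a_1$ by $pr$. So $t_1\in BP_*BP$ maps to a unit multiple of $r$. The complex $Y$ has dimension $2m^2$, and $BP_*Y$ is spanned by $1,t_1,\dots,t_1^m$. Hence the homotopy sheaves of $\Otop\wedge Y$ are the twists of the bundle $\cY$ given by the comodule
\[
\cR\{1,r,\dots,r^m\}\cong\cR[r]/(f(r)).
\]
This is the direct image of the structure sheaf of $P_1$. The cohomology of its twists is therefore that of a weighted projective stack:
\begin{equation}\label{P1}
\begin{gathered}
\textstyle\bigoplus_kH^0(P,\cY\otimes\omega^k)=\ZZ_{(p)}[a_1,\dots,a_m],\\
H^s(P,\cY\otimes\omega^k)=0\quad\text{for $s>0$, unless $s=m-1$ and $2k\leq-pm^2$.}
\end{gathered}
\end{equation}

We also need the computation of Hopkins and Miller, for which see \cite[\S2]{Nave} and \cite[\S2]{HMS}. Let $E$ be Lubin--Tate theory of height $m=p-1$ over $\bar\FF_p$, and let $G=C_p\rtimes C_{m^2}$ be the maximal finite subgroup of the stabilizer group whose order is divisible by $p$. Then
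\[
\widehat H^*(G,E_*)=\bar\FF_p[\alpha_1,\beta_1^{\pm1},\Delta^{\pm1}]/(\alpha_1^2),
\]
with generators in bidegrees $(1,2m)$, $(2,2pm)$ and $(0,2pm^2)$. In the Tate spectral sequence the classes $\alpha_1$, $\beta_1$ and $\Delta^p$ are permanent cycles. Up to units, the differentials are generated by
\[
d_{2m+1}\Delta=\alpha_1\beta_1^{m},\qquad d_{2m^2+1}(\alpha_1\Delta^{m})=\beta_1^{m^2+1},
\]
and nothing survives them.

\begin{prop}\label{gap}
We have $\pi_i\Eo=0$ for $-2m^2\leq i\leq-1$.
\end{prop}

\begin{proof}
\emph{Low filtration.} The derivative $d/dr$, alternating with its $m$-th power, gives a resolution of $\cO_P$ by the bundles $\cY\otimes\omega^{-e_s}$. Here $e_{2j}=jpm$ and $e_{2j+1}=jpm+m$. By \eqref{P1}, the groups $H^0$ of this resolution contribute to \eqref{dss} only in non-negative stems. The groups $H^{m-1}$ contribute only in filtration $s\geq m-1$, and for $s=m-1$ only in stems below $-2m^2$. So in the stems in question, $E_2$ vanishes for $s<m$.

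\medskip

\emph{High filtration.} In characteristic $p$, an automorphism of order $p$ is a translation. So the only geometric point of the special fibre with such an automorphism is $f=x^p-x$, and its automorphism group is $C_p\rtimes C_{m^2}$.

This group acts faithfully on the formal group, as one sees from its action on the parameter $t$. The height is therefore divisible by $p-1$, and hence equal to $m$. By Proposition \ref{etale}, the formal group is a universal deformation at this point. Completing $\Otop$ there thus gives $E$ with its action of $G$, and we obtain a map from \eqref{dss} to the Tate spectral sequence. We extend it linearly over $W=W(\bar\FF_p)$.

The coarse space of $P$ has relative dimension $m-1$. The higher direct images of $\omega^k$ on it are supported at this one point, where they are given by the cohomology of $G$. The Leray spectral sequence therefore gives
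\[
W\otimes H^s(P,\omega^k)\cong\widehat H^s(G,E_{2k})\qquad\text{for }s\geq m .
\]

\medskip

\emph{Comparison.} Both differentials above preserve the property of having a negative exponent of $\Delta$, and also its negation. So the monomials with a negative exponent span a direct summand $T$ of the Tate spectral sequence. It vanishes from some page on.

A monomial of positive filtration outside $T$ lies in a positive stem. On the other hand, let $\alpha_1^\epsilon\beta_1^k\Delta^{-j}$ with $j\geq1$ lie in a stem at least $-2m^2$. Then
\[
k(2pm-2)\geq2pm^2-2m^2-(2m-1)>2pm(m-1),
\]
so $k\geq m$, and the filtration is at least $2m$.

Combining the three computations, the map $W\otimes E_2\to T_2$ is injective in the stems $[-2m^2,-1]$ and surjective in the stems $[-2m^2+1,0]$. Differentials lower the stem by one, so this pair of properties passes from each page to the next. Hence $E_r$ vanishes in the stems $[-2m^2,-1]$ for large $r$. In particular no longer differentials enter these stems, and the spectral sequence converges completely there.
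\end{proof}

\begin{proof}[Proof of Theorem \ref{thmC}]
By Proposition \ref{gap}, the spectrum $\tau_{<0}\Eo\wedge Y$ has homotopy only in negative degrees. Hence
\[
\eo_{p-1}\wedge Y\simeq\tau_{\geq0}(\Eo\wedge Y),\qquad\tau_{<0}\Eo\wedge Y\simeq\tau_{<0}(\Eo\wedge Y).
\]
By \eqref{P1}, the first spectrum has homotopy $\ZZ_{(p)}[a_1,\dots,a_m]$. The second has homotopy only in odd degrees, because $m-1$ is odd.

Now $BP\wedge Y$ is a sum of even suspensions of $BP$. The Atiyah--Hirzebruch spectral sequence thus shows that $BP_*\eo_{p-1}$ is even and torsion free, and that $BP_*\tau_{<0}\Eo$ is odd. So $BP_*\eo_{p-1}$ maps onto the even part of $BP_*\Eo$. The map is rationally injective, hence injective. It remains to compute this even part.

Smashing with $BP$ commutes with the global sections of $\Otop\wedge Y$, since $P_1$ has finite cohomological dimension. The same then holds for $\Otop$, because $Y$ generates the $p$--local sphere as a thick subcategory \cite{HS}. So there is a descent spectral sequence converging to $BP_*\Eo$, whose $E_2$--term is the cohomology of $P$ with coefficients in the comodule algebra
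\[
\mathcal F=\cR\otimes_{BP_*}BP_*BP=\cR[t_1,t_2,\dots].
\]

A translation changes $t_1$ by a unit multiple of $r$. Hence $\mathcal F$ is an extended comodule algebra, and its tensor product with any comodule has no higher cohomology on $\cM$. In other words, the map from $\cM$ to the stack of formal groups is affine.

On the finite flat cover of $\cM$ given by $a_p=0$, the complement of $P$ is cut out by the regular sequence $a_1,\dots,a_m$. Therefore $H^s(P,\mathcal F\otimes\omega^*)$ vanishes unless $s=0$ or $s=m-1$, and for $s=0$ it equals $H^0(\cM,\mathcal F\otimes\omega^*)$. All internal degrees are divisible by $2m$, so there is no room for a differential between the two rows. The row $s=m-1$ is odd. We conclude that
\[
BP_*\eo_{p-1}\cong H^0(\cM,\mathcal F\otimes\omega^*)\cong\cR[t_2,t_3,\dots].
\]
The first isomorphism is induced by an edge map, so it respects products and the coaction. This is the comodule algebra induced from $(\cR,\cR[r])$. Since $\cM$ is affine over the stack of formal groups, its $\Ext$--groups over $BP_*BP$ are $H^*(\cM,\omega^*)=\Ext_{\cR[r]}(\cR,\cR)$.
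\end{proof}

\begin{cor}
The spectrum $\eo_4$ assumed in \cite{Hill} exists, as an $E_\infty$-ring. For $p=5$ and $p=7$ there is an $E_\infty$-map from $\eo_{p-1}$ to the higher real $K$-theory $E^{hG}$.
\end{cor}

\begin{proof}
For $p=5$, the Hopf algebroid of Theorem \ref{thmC} is the one studied in \cite{Hill}. The map is given by completion at the curve $y^{p-1}=x^p-x$, as in the proof of Proposition \ref{gap}.
\end{proof}

\end{document}
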